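\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\bf Boundary regularity of minimizing harmonic maps in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the dimensions in which the Schoen--Uhlenbeck boundary regularity theorem extends to Lipschitz domains. It does in dimension three, for every closed target. In every higher dimension it fails, even for maps into the round three-sphere with locally constant boundary values.
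\end{abstract}
{\small{\bf MSC 2020.} 58E20, 35B65, 35J57}

\section{Introduction}

Let $N\subset\R^m$ be a smooth closed manifold and $\Om\subset\R^n$ a bounded domain. A map $u\in H^1(\Om,N)$ is \emph{minimizing} if it has the least energy $\int_\Om|\nabla u|^2$ among the $N$-valued maps with the same trace. For $n\ge3$ such a map may be singular in the interior, on a set of dimension at most $n-3$ which is discrete if $n=3$ \cite{SU1}. Schoen and Uhlenbeck discovered that a smooth boundary is free of singularities.

\begin{Th}[\cite{SU2}]\label{SU}
If $\p\Om$ and the trace of a minimizing map $u$ are of class $C^{2,\alpha}$, then $u$ is of class $C^{2,\alpha}$ in a neighbourhood of $\p\Om$.
\end{Th}

This result was extended to $p$-energies in \cite{HL}. Its uniform versions are the basis of the estimates for the size of the singular set in \cite{AL,MMS}. The proofs use that the boundary is nearly flat at small scales, both to obtain a monotonicity formula and to reduce the problem to tangent maps on a half-space. In rough domains, continuity up to the boundary is known under convexity assumptions on the target or on the image, which also exclude interior singularities; see \cite{ZZ} and the references there.

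We ask whether minimizing maps into a general target are continuous near the boundary of a \emph{Lipschitz} domain, that is, a domain which is locally the epigraph of a Lipschitz function. As far as we know this has remained open, also for maps from a three-dimensional domain into $S^2$, the case arising in the theory of liquid crystals. The answer depends on the dimension. It is negative for $n\ge4$.

\begin{Th}\label{neg}
Let $q\in S^3$. There are a closed circular cone $\mathcal C\subset\R^4$ around the ray through $q$ and a non-constant $0$-homogeneous map $u\in H^1(\Om,S^3)$, where $\Om=B^4\setminus\mathcal C$, such that:
\begin{enumerate}
\item[$i)$] the trace of $u$ is the restriction of a smooth map defined near $\p\Om$, and it equals $q$ on $\p\mathcal C\cap B^4$;
\item[$ii)$] $u$ is the only minimizing map with this trace.
\end{enumerate}
In particular $u$ is discontinuous at $0\in\p\Om$. For $n>4$ the map $(x,y)\mapsto u(x)$ is minimizing in $\Om\times B^{n-4}$. It is discontinuous at every point of $\{0\}\times B^{n-4}$, although its trace is constant near each such point.
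\end{Th}

In dimension three the answer is positive, with no restriction on the Lipschitz constant or on the topology of the target.

\begin{Th}\label{pos}
Let $\Om\subset\R^3$ be a bounded Lipschitz domain and let $u\in H^1(\Om,N)$ be minimizing, with Lipschitz trace $\varphi$. Then
\[
\|u\|_{C^{0,\alpha}(\{x\in\overline\Om\,:\,\dist(x,\p\Om)\le d\})}\le C .
\]
Here $\alpha>0$ depends only on $\Om$ and $N$, while $d>0$ and $C$ depend in addition on upper bounds for the Lipschitz constant of $\varphi$ and for the energy of $u$. In particular $u$ has finitely many singular points.
\end{Th}

The role of the dimension can be explained as follows. The map exerts a force on the boundary. As in the Rellich estimates for harmonic functions \cite{JK}, a transversal translation shows that this force has finite total mass. For $n=3$ the vector field $x/|x|^{n-2}$ behind the monotonicity formula is bounded, so this mass controls the failure of monotonicity. For $n=4$ we instead perturb $x/|x|$, and we use in a quantitative form the null Lagrangian with which Lin \cite{Lin} proved that this map is minimizing.

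Section 2 contains the proof of Theorem \ref{pos}, and Section 3 the construction for Theorem \ref{neg}.

\section{Proof of Theorem \ref{pos}}

We write $\Theta(a,r)=r^{-1}\int_{B_r(a)}|\nabla u|^2$, and $\Pi$ for the nearest point projection onto $N$. We need three known results, for which we refer to \cite{SU1,Lu} and \cite[Chapter 2]{Si}.

\begin{enumerate}
\item[(A)] If $u$ is minimizing in $B_r(a)$ and $\Theta(a,r)\le\eps_1(N)$, then $u$ is smooth in $B_{r/2}(a)$ and $r^2|\nabla u|^2\le C\Theta(a,r)$ there.
\item[(B)] A sequence of minimizing maps with bounded energy in an open set has a subsequence converging strongly in $H^1_{\rm loc}$ to a locally minimizing map.
\item[(C)] Let $f\in H^1(S^2,N)$, $q\in N$ and $0<\tau<1/2$. Then $f$ has an extension $F\in H^1(B_1,\R^m)$ with
\[
\int|\nabla F|^2\le C\tau\|\nabla f\|_2^2+\frac C\tau\|f-q\|_2^2,\qquad
\dist(F,N)^2\le C_\tau\|f-q\|_{H^1}\|f-q\|_2 .
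\]
\end{enumerate}

Fix $L\ge1$. For an $L$-Lipschitz function $\ell:\R^2\to\R$ with $\ell(0)=0$, put $\Om_\ell=\{x_3>\ell(x')\}$ and $\Gamma=\p\Om_\ell$. We say that $u\in H^1(B_1,N)$ belongs to $\cM(\lambda)$ if, for some such $\ell$ and some $\lambda$-Lipschitz map $\varphi:B_1\to N$, we have $u=\varphi$ outside $\Om_\ell$, and $u$ has least energy among the maps that agree with it outside $\Om_\ell$ and near $\p B_1$. If $a\in\Gamma$ and $B_r(a)\subset B_1$, then $u(a+r\,\cdot)\in\cM(r\lambda)$.

We always assume $\lambda\le\lambda_0$, where $\lambda_0=\lambda_0(N)\le1/4$ is small. Unless indicated, constants in this section depend only on $L$ and $N$.

\medskip\noindent{\bf Step 1. A one-sided first variation.}
For a Lipschitz field $X$ with compact support in $B_1$ let
\[
\delta_u(X)=\int|\nabla u|^2\dv X-2\,\p_iu\cdot\p_ju\;\p_iX_j .
\]
Call $X$ \emph{inward} if $X_3\ge L|X'|$ everywhere. We claim that if $X$ is inward and supported in $B_r$, then
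\begin{equation}\label{var}
\delta_u(X)\ge-C\sqrt r\,\bigl(1+\Theta(0,r)\bigr)\,r\|\nabla X\|_\infty .
\end{equation}
In dimension three $\delta_u(X)$ does not change when $u$ and $X$ are composed with the same dilation. It therefore suffices to prove $\delta_u(X)\ge-C\sqrt\lambda(1+E)$ for $u\in\cM(\lambda)$, where $E=\int_{B_1}|\nabla u|^2$ and $\|\nabla X\|_\infty\le1$.

For $0<t\le1/2$ the map $\Phi_t=\mathrm{id}+tX$ is a bi-Lipschitz homeomorphism sending $\Om_\ell$ into itself. Hence $\Phi_t^{-1}$ sends the complement of $\Om_\ell$ into itself. Put $u_t=u\circ\Phi_t^{-1}$ and $\varphi_t=\varphi\circ\Phi_t^{-1}$. Then $v=\Pi(u_t+\varphi-\varphi_t)$ is a competitor for $u$, and $|\nabla v|\le(1+C\lambda)(|\nabla u_t|+C\lambda)$. A change of variables gives
\[
E\le\int|\nabla v|^2\le E+t\,\delta_u(X)+Ct^2E+C\lambda(1+E).
\]
The choice $t=\sqrt\lambda$ proves the claim.

\medskip\noindent{\bf Step 2. A substitute for the monotonicity formula.}
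Set
\[
r_l=2^{-l},\quad\Theta_l=\Theta(0,r_l),\quad\beta_l=\sqrt{r_l}\,(1+\Theta_l),\quad
R_l=\int_{B_{r_l}\setminus B_{r_{l+1}}}\frac{|\p_ru|^2}{|x|}.
\]
Let $\chi\in C_c^\infty(B_1)$ be radially non-increasing and equal to $1$ on $B_{1/2}$. Put $\chi_l=\chi(\cdot/r_l)$, $\psi_l=\chi_l-\chi_{l+1}\ge0$ and $\sigma_l=(1+L)\,\delta_u(\chi_le_3)$. Then $|\sigma_0|\le C\Theta_0$, and $\sigma_l\ge-C\beta_l$ by \eqref{var}.

If $|Y|\le1$ and $|\nabla Y|\le2/|x|$, both fields $\psi_l\bigl((1+L)e_3\pm Y\bigr)$ are inward. Thus, with a fixed constant $C_0$,
\begin{equation}\label{ml}
|\delta_u(\psi_lY)|\le m_l:=\sigma_l-\sigma_{l+1}+C_0\beta_l .
\end{equation}
In particular $m_l\ge0$. For $j\ge1$ consider the field
\[
Y_j=x\Bigl(\frac1{\max\{|x|,r_j\}}-2\Bigr)_+,\qquad\text{for which}\qquad
\delta_u(Y_j)=\Theta_j-\Theta_1+2\sum_{l=1}^{j-1}R_l .
\]
Since $|\nabla Y_j|\le2/\max\{|x|,r_j\}$, the same argument gives $|\delta_u(\chi_jY_j)|\le\sigma_j+C\beta_j$. We write $Y_j=\chi_jY_j+\sum_{l<j}\psi_lY_j$ and add the estimates. The $\sigma_l$ telescope, and $\beta_j\le2\beta_{j-1}$, so
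\[
\Theta_j+2\sum_{l=1}^{j-1}R_l\le C\Theta_0+C\sum_{l<j}\sqrt{r_l}\,(1+\Theta_l).
\]
The discrete Gronwall inequality bounds $\Theta_j$ by $C(1+\Theta_0)$. Summing the definition of $m_l$ as well, we obtain
\begin{equation}\label{mono}
\sup_{r\le1}\Theta(0,r)+\sum_{l\ge0}(m_l+R_l)\le C(1+\Theta_0).
\end{equation}

\medskip\noindent{\bf Step 3. A Caccioppoli inequality.}
There is $\kappa=\kappa(L)\in(0,1/2)$ such that, if $u\in\cM(\lambda)$, $\Theta_0\le\Lambda$ and $\eta>0$, then
\begin{equation}\label{cacc}
\int_{B_\kappa}|\nabla u|^2\le\eta\int_{B_1}|\nabla u|^2+C_{\eta,\Lambda}W,
\qquad W=\int_{B_1}|u-\varphi(0)|^2+\lambda^2 .
\end{equation}
Indeed, let $D_s=\{|x'|<s,\ 0<x_3-\ell(x')<s\}$. Choose $s_0$ and $\kappa$, depending on $L$, with $D_{2s_0}\subset B_{1/2}$ and $\Om_\ell\cap B_\kappa\subset D_{s_0}$. By Fubini's theorem there is $s\in(s_0,2s_0)$ for which the trace $f$ of $u$ on $\p D_s$ is in $H^1(\p D_s)$ and satisfies
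\[
\|\nabla f\|_2^2\le C(\Theta_0+\lambda^2),\qquad\|f-\varphi(0)\|_2^2\le CW.
\]
The set $D_s$ is uniformly bi-Lipschitz to a ball, so we may apply (C), with $\tau$ a small multiple of $\min\{\eta,1\}$. If $W\le W_0(\eta,\Lambda)$, the map $\Pi\circ F$ is defined, and comparison with it gives \eqref{cacc}. If $W>W_0$, then \eqref{cacc} holds with the constant $\Lambda/W_0$.

\medskip\noindent{\bf Step 4. Small energy.}
There are $\eps_0,\alpha>0$ such that, for $u\in\cM(\lambda)$,
\begin{equation}\label{eps}
\Theta_0+\lambda^2\le\eps_0\quad\Longrightarrow\quad\|u\|_{C^{0,\alpha}(B_{1/16})}\le C .
\end{equation}
Take $u_k\in\cM(\lambda_k)$ with $E_k:=\int_{B_1}|\nabla u_k|^2+\lambda_k^2\to0$. Along a subsequence $\ell_k\to\ell$ locally uniformly, and $(u_k-\varphi_k(0))/\sqrt{E_k}$ converges to some $f$, weakly in $H^1$ and strongly in $L^2$, with $\|f\|_{H^1}\le C$. Since $|\Delta u_k|\le C|\nabla u_k|^2$ in $\Om_{\ell_k}$, the limit is harmonic in $\Om_\ell\cap B_1$. Outside $\Om_\ell$ it agrees with a $1$-Lipschitz function vanishing at $0$. The boundary H\"older estimate for harmonic functions under an exterior cone condition gives $r^{-3}\int_{B_r}|f|^2\le Cr^{\gamma}$ with $\gamma=\gamma(L)>0$.

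Apply \eqref{cacc} with $\eta=\kappa/2$ and $\Lambda=1$ at the scales $1,\kappa,\dots,\kappa^{j-1}$. This gives
\[
\limsup_{k\to\infty}\frac{\Theta_{u_k}(0,\kappa^j)}{E_k}\le2^{-j}+C\sum_{i<j}2^{i-j}\kappa^{\gamma i}.
\]
Fix $j$ so that the right side is less than $1/4$, and put $\tau=\kappa^j$. It follows by contradiction that
\[
\Theta(0,\tau)+(\tau\lambda)^2\le\tfrac12(\Theta_0+\lambda^2)
\]
whenever $\Theta_0+\lambda^2$ is small enough. Iteration yields $\Theta(a,r)\le C\eps_0r^{2\alpha}$ for $a\in\Gamma\cap B_{1/2}$ and $r\le1/2$, where $\tau^{2\alpha}=1/2$. By (A) we then have $|\nabla u|\le C\dist(\cdot,\Gamma)^{\alpha-1}$ in $B_{1/4}$. These two bounds and Morrey's lemma prove \eqref{eps}.

\medskip\noindent{\bf Step 5. Compactness.}
Let $u_k\in\cM(\lambda_k)$ have bounded energy, with $\lambda_k\to0$. Pass to a subsequence such that $\ell_k\to\ell$, $u_k\rightharpoonup u$ and $|\nabla u_k|^2dx\rightharpoonup\mu$. Then $u$ equals a constant $q$ outside $\Om_\ell$. By (B) it is locally minimizing in $\Om_\ell\cap B_1$, and $\mu=|\nabla u|^2dx$ off $\Gamma$. We show that $\mu(\Gamma\cap B_1)=0$, so that $u_k\to u$ strongly in $H^1_{\rm loc}(B_1)$.

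Let $K\subset\Gamma\cap B_1$ be compact. By \eqref{mono}, $\Theta_{u_k}(a,r)$ is uniformly bounded for $a\in\p\Om_{\ell_k}$ near $K$ and small $r$. We can therefore pass to the limit in the rescaled inequality \eqref{cacc}. With Poincar\'e's inequality for $u-q$ this gives
\[
\mu(B_{\kappa r/2}(a))\le\eta\,\mu(B_{2r}(a))+C'\int_{B_{2r}(a)}|\nabla u|^2\qquad(a\in K),
\]
where $C'$ is independent of $a$ and $r$. Sum over a maximal $\kappa r/2$-separated subset of $K$ and let $r\to0$. We obtain $\mu(K)\le C(L)\,\eta\,\mu(K)$, and hence $\mu(K)=0$.

\medskip\noindent{\bf Step 6. The energy becomes small at a definite scale.}
We claim that for every $\Lambda$ there is $J$ with the following property: if $u\in\cM(\lambda_0)$ and $\Theta_0\le\Lambda$, then $\Theta_j+r_j^2\le\eps_0$ for some $j\le J$.

Otherwise, for every $k$, let $u_k$ be a counterexample with $J=k^2+1$. By \eqref{mono} there is $j_k\in\{k,2k,\dots,k^2\}$ such that, for the map $u_k$,
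\[
\sum_{j_k\le l<j_k+k}(m_l+R_l)\le\frac{C(1+\Lambda)}k .
\]
By \eqref{mono} and Step 5, a subsequence of $v_k=u_k(r_{j_k}\cdot)$ converges strongly in $H^1_{\rm loc}(B_1)$ to a map $v$ with $\Theta_v(0,1/2)\ge\eps_0$. The bound on the $R_l$ shows that $v(x)=f(x/|x|)$ with $f\in H^1(S^2,N)$. The bound on the $m_l$ and \eqref{ml} show that
\begin{equation}\label{stat}
\delta_v(Y)=0\qquad\text{for every }Y\in C_c^1(B_{1/2}\setminus\{0\},\R^3).
\end{equation}
Here the support of $Y$ may cross $\Gamma$. Moreover $f$ equals a constant $q$ near $-e_3$.

For $a\ne0$ homogeneity gives $\Theta_v(a,r)\to0$ as $r\to0$. Applying (A) or \eqref{eps} to $v_k$, we see that $f$ is continuous on $S^2$, and smooth and harmonic on $\{f\ne q\}$. In \eqref{stat} take $Y=\eta(|x|)Z(x/|x|)$ with $Z$ tangent to $S^2$. This says that $f$ is stationary for all inner variations of $S^2$. Its Hopf differential is therefore holomorphic on $S^2$, and so it vanishes, as in Lemaire's argument \cite{Le}. Thus $f$ is weakly conformal.

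Put $g=|f-q|^2$. Where $g>0$, the vector $\Delta f$ is normal to $N$ and bounded by $C|\nabla f|^2$, while the normal component of $f-q$ is $O(g)$. Together with conformality this gives
\[
\Delta g\ge(2-C_1g)|\nabla f|^2,\qquad|\nabla g|^2\le2g|\nabla f|^2,\qquad
\Delta\log g\ge-C_1|\nabla f|^2 .
\]
Hence $\log g+C_1g$, with the value $-\infty$ allowed, is subharmonic in $\{g<1/C_1\}$. It equals $-\infty$ near $-e_3$, and thus on the whole component of this set containing $-e_3$. That component is then open and closed in $S^2$. So $f\equiv q$, which contradicts $\Theta_v(0,1/2)\ge\eps_0$.

\medskip\noindent{\bf Step 7. Conclusion.}
In the setting of the theorem, extend $\varphi$ to a Lipschitz map from a neighbourhood of $\p\Om$ into $N$, and extend $u$ by $\varphi$ outside $\Om$. There are $L$ and $r_*>0$ such that for every $a\in\p\Om$, after a rotation, $u(a+r_*\,\cdot)\in\cM(\lambda_0)$, with uniformly bounded energy. Step 6 and \eqref{eps} give a H\"older bound in $B_{r_*r_J/16}(a)$. The interior singular set is discrete and is now contained in a compact subset of $\Om$, so it is finite.\hfill$\Box$

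\section{Proof of Theorem \ref{neg}}

In this section integrals without a domain, norms, $\nabla$ and $\dv$ refer to $S^3$. We write its points as
\[
\theta=\cos\rho\;q+\sin\rho\;\omega,\qquad0\le\rho\le\pi,\quad\omega\perp q,\quad|\omega|=1,
\]
and we also denote the identity map by $\theta$. The cone will be $\mathcal C=\{r\theta:r\ge0,\ \rho\le\eps\}$ with $\eps$ small. The positive constants $c,C$ do not depend on $\eps$.

\subsection{A harmonic map which is constant on a small cap}

The map $U=\cos h(\rho)\,q+\sin h(\rho)\,\omega$ is harmonic where
\begin{equation}\label{ode}
h''+2\cot\rho\;h'=\frac{\sin2h}{\sin^2\rho}.
\end{equation}
Put $\gamma(\rho)=\min\{1,\eps^3\rho^{-3}\}$.

\begin{Prop}\label{P1}
For arbitrarily small $\eps>0$, equation \eqref{ode} has a solution on an open interval containing $[\eps,\pi)$ such that $h(\eps)=0$ and, on $[\eps,\pi)$,
\[
h'\ge\tfrac12,\qquad|h'-1|+\frac{|h-\rho|}{\sin\rho}\le C\gamma .
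\]
\end{Prop}

\noindent{\bf Proof.}
For $h=\rho+\eta$ the equation reads
\[
\mathcal L\eta:=\eta''+2\cot\rho\;\eta'+\Bigl(4-\frac2{\sin^2\rho}\Bigr)\eta=\mathcal N(\rho,\eta).
\]
Here $\mathcal N(\rho,0)=0$, and $|\p_\eta\mathcal N|\le C|\eta|/\sin\rho$ as long as $|\eta|/\sin\rho$ is bounded. The kernel of $\mathcal L$ is spanned by $j(\rho)$ and $j(\pi-\rho)$, where
\[
j(\rho)=\frac1{\sin(\sqrt5\,\pi)}\,\frac d{d\rho}\,\frac{\sin(\sqrt5(\pi-\rho))}{\sin\rho}.
\]
We have $|j|\le C\mu$, with $\mu=(\pi-\rho)\rho^{-2}$, and $|j'|\le C\rho^{-3}$. As $\rho\to0$, $j\sim-\rho^{-2}$ and $j'\sim2\rho^{-3}$. The Wronskian is a non-zero multiple of $\sin^{-2}\rho$. If $|F|\le\mu^2/\sin\rho$, variation of constants starting from $\pi$ therefore solves $\mathcal L\eta=F$ with $|\eta|\le C\mu/\rho$ and $|\eta'|\le C\rho^{-4}$.

For small $\sigma>0$ we work on $[\sigma^{1/3}/2,\pi)$, where $\sigma\mu\le C\sin\rho$. In the norm $\sup|\eta|/\mu$, the map $\eta\mapsto\sigma j+\mathcal L^{-1}\mathcal N(\cdot,\eta)$ is a contraction of the ball of radius $\sigma$ around $\sigma j$, with constant $O(\sigma^{2/3})$. Its fixed point satisfies
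\[
\eta=\sigma j+O(\sigma^2\mu/\rho),\qquad\eta'=\sigma j'+O(\sigma^2\rho^{-4}).
\]
Thus $h'\ge1/2$, and $h$ vanishes at a point $\eps=\sigma^{1/3}(1+o(1))$. The remaining bounds follow.\hfill$\Box$

\medskip
We set $U=q$, that is $h=0$, on the cap $\{\rho\le\eps\}$. Then $U$ is Lipschitz, uniformly in $\eps$. In $\{\rho>\eps\}$, the pole $-q$ included, it is weakly harmonic and hence smooth. The map of Theorem \ref{neg} is
\[
u(x)=U(x/|x|).
\]
To check $i)$, use the continuation of the solution $h$ across $\rho=\eps$. Near $\p\mathcal C$ replace the angle $h(\rho)$ by $\chi(|x|)h(\rho)$, where $\chi$ is smooth, vanishes near $0$ and equals $1$ near $1$. This defines a smooth map near $\p\Om$ with the same trace as $u$.

Let $R(\theta)\in SO(4)$ be the rotation by the angle $\rho-h(\rho)$ in the plane of $q$ and $\omega$, so that $RU=\theta$. Then $|R-I|\le C\rho\gamma$ and $|\nabla R|\le C\gamma$. We shall use the bounds
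\begin{equation}\label{norms}
\begin{gathered}
\|\gamma\|_1\le C\eps^2,\qquad\|\gamma\|_2\le C\eps^{3/2},\qquad\|\gamma\|_3\le C\eps,\\
\|\rho\gamma\|_2\le C\eps^{5/2},\qquad\|\rho\gamma\|_\infty\le\eps .
\end{gathered}
\end{equation}

\subsection{The second variation}

For $w\in H^1(S^3,\R^4)$ put $\tilde w=Rw$ and
\[
Q(w)=\int|\nabla w|^2+(1-|\nabla U|^2)|w|^2,\qquad
Q_0(\tilde w)=\int|\nabla\tilde w|^2-2|\tilde w|^2 .
\]
Let $J$ be the $L^2$-projection of $\tilde w$ onto the space of fields $a-(a\cdot\theta)\theta$, $a\in\R^4$. These fields correspond to translations of $x/|x|$. Set
\[
z=\tilde w-J,\qquad\nu=\|w\|_2,\qquad\zeta=\|z\|_{H^1}.
\]
Then $\|J\|_{C^1}\le C\nu$ and $\|z\|_2\le\nu$. By \eqref{norms} and the embedding $H^1\subset L^6$,
\begin{equation}\label{QQ}
\begin{aligned}
|Q(w)-Q_0(\tilde w)|&\le C\int\gamma\,|\tilde w|\,(|\tilde w|+|\nabla\tilde w|)\\
&\le C(\eps^2\nu^2+\eps^{3/2}\nu\zeta+\eps\zeta^2)\le C(\eps^2\nu^2+\eps\zeta^2).
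\end{aligned}
\end{equation}

For a tangent field $Y$ on $S^3$, Bochner's formula gives
\[
Q_0(Y)=\int|\dv Y|^2+|\operatorname{curl}Y|^2-3|Y|^2 .
\]
The Hodge Laplacian has the eigenvalues $3,8,15,\dots$ on gradient fields, the first eigenspace being the space above, and $4,9,\dots$ on divergence-free fields. If $Z$ is the component of $Y$ orthogonal to that first eigenspace, it follows that
\begin{equation}\label{gap}
Q_0(Y)\ge c\|Z\|_{H^1}^2,\qquad Q_0(Y)\ge\tfrac58\|\dv Z\|_2^2 .
\end{equation}
So $Q_0$ degenerates exactly on translations. The constraint on the cap removes this degeneracy.

\begin{Prop}\label{P2}
Let $w\in H^1(S^3,\R^4)$ vanish on the cap. Then $Q(w)\ge c\,\eps^3\nu^2$ in each of the following cases:
\begin{enumerate}
\item[$i)$] $w\cdot U=0$;
\item[$ii)$] $|U+w|=1$ and $\nu\le\eps^4$.
\end{enumerate}
\end{Prop}

\noindent{\bf Proof.}
$i)$ Averaging over the rotations that fix $q$ splits $w$ into an equivariant part and a part with zero average. They are orthogonal both for $Q$ and in $L^2$, so we treat them separately.

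If $w$ has zero average, then $J=a-(a\cdot\theta)\theta$ with $a\perp q$, because $R$ is equivariant. On the cap we have $|z|=|J|\ge|a|/2$. Hence $\zeta\ge c\|z\|_6\ge c\,\eps^{1/2}|a|$, and so $\zeta^2\ge c\,\eps\nu^2$. Now \eqref{QQ} and \eqref{gap} give $Q(w)\ge c\,\zeta^2\ge c\,\eps\nu^2$.

An equivariant field has the form $w=\phi(\rho)(-\sin h\;q+\cos h\;\omega)$ with $\phi(\eps)=0$. By density we may suppose that $\phi$ vanishes near $\pi$. Then
\[
Q(w)=4\pi\int_\eps^\pi\Bigl[\phi'^2+\Bigl(1+\frac{2\cos2h}{\sin^2\rho}\Bigr)\phi^2\Bigr]\sin^2\rho\,d\rho .
\]
Differentiation of \eqref{ode} shows that $\psi=h'\sin\rho$ solves the Euler equation of this form. Since $\psi$ is comparable to $\sin\rho$, the substitution $\phi=\psi g$ gives
\[
Q(w)=4\pi\int_\eps^\pi g'^2\psi^2\sin^2\rho\,d\rho\ge c\int_\eps^\pi g'^2\sin^4\rho\,d\rho .
\]
As $g(\eps)=0$, the Cauchy--Schwarz inequality yields $g^2\le C(\eps^{-3}+(\pi-\rho)^{-3})Q(w)$. Integrating against $\sin^4\rho$ we get $\nu^2\le C\eps^{-3}Q(w)$.

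$ii)$ If $\|\nabla w\|_2\ge\|\nabla U\|_\infty\,\nu$, then $Q(w)\ge\nu^2$. Otherwise $\|w\|_{H^1}\le C\nu$. Write $w=w^T+sU$, where $w^T\cdot U=0$ and $s=-|w|^2/2$. Then
\[
Q(w)=Q(w^T)+\int\bigl(|\nabla s|^2+s^2\bigr)
+2\int\bigl(s\,\p_iw^T\cdot\p_iU-\p_is\;w^T\cdot\p_iU\bigr).
\]
The last integral is at most $C\int|w|^2(|w|+|\nabla w|)\le C\nu^3$ in modulus. Also $\|w^T\|_2^2\ge\nu^2-C\nu^4$. We conclude by $i)$.\hfill$\Box$

\subsection{The null Lagrangian and its boundary term}

Let $v$ be an $S^3$-valued map in $H^1_{\rm loc}(\R^4)$, with Jacobian matrix $M$. Put $P_v=I-v\otimes v$, so that $M=P_vM$. Write $P_vMP_v=\frac13(\tr M)P_v+M^s+M^a$, with $M^s$ symmetric and $M^a$ antisymmetric. Lin's inequality \cite{Lin}, with its remainder, is the identity
\begin{equation}\label{lin}
|M|^2-\tfrac12\bigl((\tr M)^2-\tr M^2\bigr)=|Mv|^2+\tfrac32|M^s|^2+\tfrac12|M^a|^2 .
\end{equation}
The right side has the form $|\mathbb A(v)M|^2$, where $\mathbb A(v)$ is a linear map depending smoothly on $v$.

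The expression $(\tr M)^2-\tr M^2$ is a sum of Jacobians. It is the divergence of $(\tr M)v-Mv$. Write $x=e^t\theta$, regard $v$ as a function of $(t,\theta)$, and decompose $v=V+f\theta$ with $V$ tangent to $S^3$. Computing the flux, for smooth maps and then by density, we find for almost every $t$
\[
\frac12\int_{|x|<e^t}\bigl((\tr M)^2-\tr M^2\bigr)dx=e^{2t}\cB(v),\qquad
\cB(v)=\int f\dv V+\tfrac32f^2+\tfrac12|V|^2 .
\]
Therefore
\begin{equation}\label{D}
\cD(v):=\int\bigl(|v_t|^2+|\nabla v|^2\bigr)-e^{-2t}\frac d{dt}\bigl(e^{2t}\cB(v)\bigr)
=e^{2t}\int|\mathbb A(v)M|^2\ge0 .
\end{equation}
Note that $\cD(\theta)=0$.

From now on $v$ is a competitor for $u$, extended by $U$ to $\R^4\setminus\Om$. We put
\[
w=v-U,\qquad\tilde v=Rv=\theta+\tilde w,\qquad
b=\cB(v)-\cB(U),\qquad\tilde b=\cB(\tilde v)-\cB(\theta).
\]
The quantities $\nu$ and $\zeta$ now depend on $t$, as does $X\ge0$, defined by
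\[
X^2=\zeta^2+\|w_t+w\|_2^2 .
\]

\begin{Prop}\label{P3}
For almost every $t$ with $\nu(t)\le\eps^{2/3}$ we have
\begin{align}
X^2&\le C\bigl(\cD(\tilde v)+\nu^3\bigr),\label{e1}\\
\cD(v)-\cD(U)&\ge\tfrac12\cD(\tilde v)-C\eps^2(X^2+\nu^2)-C\eps^3,\label{e2}\\
|b-\tilde b|&\le C\eps^{5/2}(\nu+\zeta),\label{e3}\\
|\tilde b+\nu^2|&\le C\nu^{2/3}(\nu^2+\zeta^2).\label{e4}
\end{align}
Moreover $\cD(U)\le C\eps^3$.
\end{Prop}

\noindent{\bf Proof.}
Write $\tilde w=Y+s\theta$ with $Y$ tangent. Then $s=-|w|^2/2$ and $z=Z+s\theta$, where $Z=Y-J$. Since $|z|\le C$, we have $\|z\|_4^2\le\|z\|_3\|z\|_6\le C\nu^{2/3}\zeta$. Hence
\begin{equation}\label{s}
\|s\|_2\le C(\nu^2+\nu^{2/3}\zeta),\qquad\|s\|_1+\|s_t\|_1\le C\nu(\nu+X).
\end{equation}

\noindent{\bf Estimate \eqref{e1}.} Put $P=Y_t+Y$. We expand the definition of $\cD(\tilde v)$, integrate by parts on $S^3$, and use $(1+s)s_t=-Y\cdot Y_t$. This gives the identity
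\[
\cD(\tilde v)=Q_0(Y)+\int|P|^2+P\cdot\nabla s+|\nabla s|^2+s_t^2+(3s-s_t)\dv Y .
\]
Split $\dv Y=\dv Z+\dv J$. By \eqref{gap}, $\int|s_t\dv Z|\le\frac12\|s_t\|_2^2+\frac45Q_0(Y)$. Consequently
\[
\cD(\tilde v)\ge c\bigl(\|Z\|_{H^1}^2+\|P\|_2^2+\|\nabla s\|_2^2+\|s_t\|_2^2\bigr)
-C\|s\|_2^2-C\nu\bigl(\|s\|_1+\|s_t\|_1\bigr).
\]
The first bracket is at least $cX^2-C\|s\|_2^2$. By \eqref{s},
\[
\cD(\tilde v)\ge cX^2-C\nu^{4/3}X^2-C\nu^2X-C\nu^3,
\]
and \eqref{e1} follows because $\nu$ is small.

\noindent{\bf Estimate \eqref{e2}.} The last expression in \eqref{D}, the bounds on $R$ and \eqref{norms} give
\[
\bigl|\cD(v)^{1/2}-\cD(\tilde v)^{1/2}\bigr|
\le C\|\gamma\|_2+C\bigl\|\rho\gamma\,(|\nabla\tilde w|+|\tilde w_t|)\bigr\|_2
\le C\eps^{3/2}+C\eps(X+\nu).
\]
For $v=U$ this says $\cD(U)\le C\eps^3$. For general $v$ it then gives \eqref{e2}.

\noindent{\bf Estimate \eqref{e3}.} The symmetric bilinear form associated with $\cB$ satisfies $|\cB(F,G)|\le C\|F\|_2\|G\|_{H^1}$ and $\cB(F,\theta)=\frac32\int F\cdot\theta$. We have
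\[
b-\tilde b=2\cB(U-\theta,w)+2\cB(w-\tilde w,\theta)+\cB(w-\tilde w,w+\tilde w).
\]
It remains to note that $\|U-\theta\|_2+\|w-\tilde w\|_2\le C\eps^{5/2}$ and $\|w-\tilde w\|_1\le C\eps^{5/2}\nu$, by \eqref{norms} and $|w|\le2$.

\noindent{\bf Estimate \eqref{e4}.} From $|\tilde v|=1$ we get $\tilde b+\nu^2=\int s\dv Y+s^2$, and we apply \eqref{s}.\hfill$\Box$

\subsection{Minimality}

We show that $v\ne u$ implies
\[
\mathcal E:=\int_\Om\bigl(|\nabla_xv|^2-|\nabla_xu|^2\bigr)dx>0 .
\]
The proof distinguishes three ranges of scales, according to the size of $\nu$. The gain from Proposition \ref{P2} will be of relative order $\eps^{3/2}$, and the errors of order $\eps^{5/3}\log(1/\eps)$.

\medskip\noindent{\bf Step 1. Three expressions for the energy.}
We have $\mathcal E=\int_\R e^{2t}G\,dt$, where $G=\int|v_t|^2+|\nabla v|^2-|\nabla U|^2$. Recall that $U$ is harmonic off the cap, $w$ vanishes on the cap, and $2U\cdot w=-|w|^2$. Hence $G=\|w_t\|_2^2+Q(w)-\nu^2$. The same computation applies to $\tilde v$ and $\theta$, with $Q_0$ in place of $Q$. Together with \eqref{D} this gives
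\begin{align}
e^{2t}G&=e^{2t}\bigl(\cD(v)-\cD(U)\bigr)+(e^{2t}b)'\label{G1}\\
&=e^{2t}\bigl(\cD(\tilde v)+Q(w)-Q_0(\tilde w)\bigr)+(e^{2t}\tilde b)'\label{G2}\\
&=e^{2t}\bigl(\|w_t+w\|_2^2+Q(w)\bigr)-(e^{2t}\nu^2)' .\label{G3}
\end{align}

\medskip\noindent{\bf Step 2. Choice of the scales.}
The function $\nu$ is continuous, bounded, and zero for $t\ge0$. If $\nu\le\eps^4$ everywhere, then $\mathcal E>0$ by \eqref{G3} and Proposition \ref{P2}. Otherwise let $T$ be the largest $t$ with $\nu(t)=\eps^4$. If $\nu$ takes the value $\eps^{2/3}$, let $t_0$ be the largest $t$ at which it does. If it does not, define $t_0$ by $\eps^{2/3}e^{t_0}=\eps^4e^T$. In both cases $t_0<T$, and $\nu\le\eps^{2/3}$ on $[t_0,\infty)$.

Put $A=e^t\nu$ and $H=\max_{t\ge t_0}A>0$. Then $|A'|\le e^t\|w_t+w\|_2$, and
\begin{equation}\label{H}
e^{t_0}\le\eps^{-2/3}H,\qquad e^T\le\eps^{-4}H,\qquad
\int_{t_0}^{T+2}A^2dt\le CH^2\log\frac1\eps .
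\end{equation}
The last bound follows from the second one and $A\le\min\{H,e^t\}$.

Choose $t_1\in(t_0,t_0+1)$ and $t_2\in(T+1,T+2)$, outside the exceptional null sets, at which $e^{2t}\zeta^2$ does not exceed its mean over the respective interval. Define
\[
I=\int_{t_0}^{t_2}e^{2t}X^2dt,\qquad
I_\infty=\int_{t_2}^\infty e^{2t}\bigl(\|w_t+w\|_2^2+Q(w)\bigr)dt .
\]
For $t\ge T$ we have $Q(w)\ge c\,\eps^3\nu^2$ and $\zeta^2\le C(Q(w)+\nu^2)$. Therefore
\begin{equation}\label{good}
e^{2t_1}\zeta(t_1)^2\le I,\qquad e^{2t_2}\zeta(t_2)^2\le I+C(I_\infty+H^2).
\end{equation}

\medskip\noindent{\bf Step 3. The errors.}
We use \eqref{G1} on $(-\infty,t_1)$, \eqref{G2} on $(t_1,t_2)$ and \eqref{G3} on $(t_2,\infty)$. The term $e^{2t}b$ is the integral of an $L^1$ function over $\{|x|<e^t\}$, so it tends to zero as $t\to-\infty$. We obtain
\begin{align*}
\mathcal E={}&\int_{-\infty}^{t_1}e^{2t}\bigl(\cD(v)-\cD(U)\bigr)dt
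+\int_{t_1}^{t_2}e^{2t}\bigl(\cD(\tilde v)+Q(w)-Q_0(\tilde w)\bigr)dt+I_\infty\\
&+e^{2t_1}(b-\tilde b)(t_1)+e^{2t_2}(\tilde b+\nu^2)(t_2).
\end{align*}
For $t<t_0$ we only use $\cD(v)-\cD(U)\ge-C\eps^3$. For $t_0<t<t_2$ we use \eqref{e2} and \eqref{QQ}. Up to a term $-C\eps^3$ when $t<t_1$, both brackets are at least
\[
\tfrac12\cD(\tilde v)-C\eps X^2-C\eps^2\nu^2
\ \ge\ \bigl(\tfrac12-C\eps\bigr)\cD(\tilde v)+\eps X^2-C\eps\nu^3-C\eps^2\nu^2
\ \ge\ \eps X^2-C\eps^{5/3}\nu^2 .
\]
Here we used \eqref{e1}, then $\cD(\tilde v)\ge0$ and $\nu\le\eps^{2/3}$. By \eqref{e3}, \eqref{e4} and \eqref{good}, the two boundary terms are together bounded in modulus by
\[
C\eps^{5/2}e^{t_0}\bigl(H+\sqrt I\bigr)+C\eps^{8/3}(H^2+I+I_\infty).
\]
By \eqref{H} we have $\eps^3e^{2t_0}\le\eps^{5/3}H^2$ and $\eps^{5/2}e^{t_0}\le\eps^{11/6}H$. Collecting the terms,
\begin{equation}\label{final}
\mathcal E\ge\tfrac12(\eps I+I_\infty)-C\eps^{5/3}H^2\log\frac1\eps .
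\end{equation}

\medskip\noindent{\bf Step 4. The gain.}
Since $A$ vanishes for large $t$,
\[
I_\infty\ge\int_{t_2}^\infty\bigl(A'^2+c\,\eps^3A^2\bigr)dt\ge c\,\eps^{3/2}\max_{t\ge t_2}A^2 .
\]
If this maximum is at least $H^2/4$, then $I_\infty\ge c\,\eps^{3/2}H^2$. Otherwise $A(t_2)<H/2$, and $A(t_*)=H$ for some $t_*\in[t_0,t_2)$. From $e^{t_*}\ge H\ge\eps^4e^T$ we get $t_2-t_*\le C\log(1/\eps)$, and hence
\[
\eps I\ge\eps\int_{t_*}^{t_2}A'^2dt\ge\frac{c\,\eps H^2}{\log(1/\eps)}\ge c\,\eps^{3/2}H^2 .
\]
In both cases \eqref{final} gives $\mathcal E>0$, once $\eps$ is smaller than a constant independent of $v$. This proves $ii)$.

For $n>4$, apply $ii)$ to the restriction of a competitor to $\Om\times\{y\}$, for almost every $y\in B^{n-4}$, and integrate in $y$.\hfill$\Box$

\end{document}
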